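\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}
\usepackage{enumerate}

\newcommand{\vs}{\vspace{0.4cm}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Tot}{Tot}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Odd Euler characteristic in nearly minimal dimension]{Highly orientable manifolds with odd Euler characteristic in nearly minimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A manifold is $k$-orientable if its Stiefel-Whitney classes vanish in all positive degrees below $2^k$. Hoekzema proved that a $k$-orientable manifold or Poincar\'e complex can have odd Euler characteristic only in dimensions divisible by $2^{k+1}$, and asked whether this is sharp beyond the cases $k\leq 3$ given by the projective planes. We prove that it is sharp up to a factor polynomial in $k$: for every $k$ there is a closed $k$-orientable piecewise linear manifold with odd Euler characteristic in dimension $2^{k+O(\log k)}$. The main step is a horizontal vanishing line, of height quadratic in $k$, in the Adams spectral sequence of a mod $32$ bordism theory of $k$-orientable manifolds. We obtain it by iterating the Tate construction.
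\end{abstract}

\maketitle

\section{Introduction}

The projective planes over the real numbers, the complex numbers, the quaternions and the octonions have Euler characteristic $\chi=1$ or $3$. Their dimensions are $2$, $4$, $8$ and $16$, and their first non-zero Stiefel-Whitney classes lie in degrees $1$, $2$, $4$ and $8$. Hoekzema introduced the following notion in order to study this pattern.

\begin{df}[\cite{Hoe17}]
A manifold, Poincar\'e complex or stable spherical fibration is \emph{$k$-orientable} if its Stiefel-Whitney classes $w_1,\dots,w_{2^k-1}$ are zero.
\end{df}

She proved that the dimension of a $k$-orientable manifold or Poincar\'e complex with odd $\chi$ is divisible by $2^{k+1}$, and asked whether the theorem is strict. The four planes show that it is for $k\leq 3$. There is no fifth plane, by the solution of the Hopf invariant one problem, so the examples give no indication of what happens for large $k$.

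Let $d(k)$ be the least positive dimension of a $k$-orientable piecewise linear (PL) manifold with odd Euler characteristic. The main result of this paper determines its exponential rate of growth:

\begin{thm}[Corollary \ref{mainthm2}]\label{mainthm}
For every $k\geq 1$ we have
\[
2^{k+1}\leq d(k)\leq 2^{k+49}\,k^{12}.
\]
In particular $d(k)=2^{k+O(\log k)}$. The same bounds hold for topological manifolds and for Poincar\'e complexes.
\end{thm}

Asymptotically, one further step of orientability therefore costs a factor of two in the dimension, just as it does for the projective planes. In Hoekzema's theorem the number $2^{k+1}$ cannot be replaced by one that grows like $(2+\epsilon)^k$, for any $\epsilon>0$.

The manifolds come from the Pontryagin-Thom construction. It is not hard to write down a homology class in a Thom spectrum that such a manifold could represent. The difficulty is to show that a small power of this class survives the Adams spectral sequence. The class has degree about $2^k$, and we can only afford a power that is polynomial in $k$. The following statement provides the control that we need. In it, $MOr_k$ is the Thom spectrum of $k$-orientable vector bundles and $t:\Sigma^\infty\RP^\infty_+\to\Sph$ is the transfer. The exponent of a spectrum, recalled in Section \ref{expsection}, bounds the length of the differentials in its mod $2$ Adams spectral sequence.

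\begin{thm}[Theorem \ref{nilp2}]\label{nilp}
Let $R$ be an $E_\infty$-ring with a unital map $MOr_k\to R$, and let $N$ be an $R$-module such that $1_N\wedge t^{\wedge s}$ is null. Then $N$ has exponent at most $k(s-1)+1$.
\end{thm}

We force the transfer to be nilpotent mod $32$ by adjoining a spherical fibration. This fibration is a PL bundle in a range of dimensions that is exponential in $s$, so we can take $s$ linear in $k$. Finally, an explicit product of projective bundles lets us pass from bordism with coefficients in $\Z/32$ to closed manifolds.

\vs

The strictness question was taken up again in \cite{Hoe20}, where the Rosenfeld planes are examined as candidates. It also arises in the computation of cut-and-paste groups in \cite{HSV25}. These papers leave open the existence of examples for $k\geq4$. Several of our tools have predecessors. We use the language of descent up to nilpotence developed by Mathew, Naumann and Noel \cite{MNN17,Mat17}. The principle that the Tate construction makes more bundles orientable appears, for the circle group, in the sharp construction of Ando, French and Ganter \cite{AFG08} and its refinement by Carmeli and Luecke \cite{CL25}. Lemma \ref{doubling} is an elementary case of a phenomenon established in general by Kuhn \cite{Kuh18}. The use of powers to remove obstructions in Section \ref{powersection} follows Hopkins and Smith \cite{HS98}.

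Theorem \ref{mainthm} does not decide whether the dimension $2^{k+1}$ itself is always attained, and we have not tried to optimise the polynomial factor. We also do not claim that our manifolds are smoothable. For $k\geq 2$ the smooth theory maps to real $K$-theory, on which the transfer is not nilpotent mod $32$, so a smooth version would need a further idea.

\subsubsection*{Conventions}
Manifolds are closed, and $k\geq1$. (Co)homology has coefficients in $\Z/2$ unless others are shown. We write $\Sph$ for the sphere spectrum, $H$ for the mod $2$ Eilenberg-MacLane spectrum, and $Q=\Omega^\infty\Sigma^\infty$. Stable bundles are normalised to have rank zero when we form Thom spectra.

\section{Preliminaries}

In this section we collect what we need about Thom spectra, exponents and the Tate construction.

\subsection{Thom spectra}\label{thomsection}

Let $BG$ be the classifying space for stable spherical fibrations and $BSG$ its oriented version. A pointed map $\xi:Z\to BG$ has a Thom spectrum $M\xi$ with a unit $\Sph\to M\xi$. We use two facts from \cite[Chapter IX]{LMS86}.

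\begin{enumerate}
\item If $Z=\Sigma Y$ and $\xi$ has clutching function $g:Y\to G\subset QS^0$, then $M\xi$ is the cofibre of $g-1:\Sigma^\infty Y\to\Sph$.
\item The Thom spectrum of the infinite loop map $QZ\to BG$ extending $\xi$ is an $E_\infty$-ring. It receives a unital map from $M\xi$.
\end{enumerate}

Call a map of connected spaces \emph{trivial below $c$} if it induces zero on $H_i$ for $0<i<c$.

\begin{lem}\label{Qlemma}
If $Z\to BSG$ is trivial below $c$, then so is its extension $QZ\to BSG$. In particular, the Stiefel-Whitney classes of the extension vanish in degrees $0<i<c$.
\end{lem}

\begin{proof}
The homology of $QZ$ is generated by $\widetilde H_*(Z)$ under products and Dyer-Lashof operations \cite[Part I]{CLM76}. These do not lower degrees, and infinite loop maps preserve them.
\end{proof}

Let $BOr_k$ be the homotopy fibre of the map $BO\to\prod_{i<k}K(\Z/2,2^i)$ given by the classes $w_{2^i}$. A stable vector bundle lifts to $BOr_k$ exactly when it is $k$-orientable \cite[Section 4]{Hoe17}. The map $BOr_k\to BSO$ is trivial below $2^k$. Its Thom spectrum is $MOr_k$.

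\subsection{Exponents}\label{expsection}

Let $I$ be the fibre of the unit $\Sph\to H$.

\begin{df}[see \cite{Mat17}]
A spectrum $N$ has \emph{exponent at most $e$} if the map $I^{\wedge e}\wedge N\to N$ is null.
\end{df}

An $H$-module has exponent at most $1$. The exponent does not increase on passing to a retract. If $N'\to N\to N''$ is a cofibre sequence, then the exponent of $N$ is at most the sum of the exponents of $N'$ and $N''$.

The cosimplicial spectrum $H^{\wedge(\bullet+1)}\wedge N$ has partial totalisations $\Tot_j$, and the fibres of the maps $N\to\Tot_j$ form the Adams tower $I^{\wedge(j+1)}\wedge N$ \cite[Section 2]{MNN17}. A class in $H_*(N)$ is \emph{primitive} if its two images in $\pi_*(H\wedge H\wedge N)$ agree.

\subsection{The Tate construction}\label{tatesection}

Give a spectrum $N$ the trivial action of the group $C_2$ of order two, and write $TN=N^{tC_2}$ for the cofibre of the norm map
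\[
N\wedge\RP^\infty_+=N_{hC_2}\longrightarrow N^{hC_2}.
\]
The norm followed by the restriction $N^{hC_2}\to N$ is $1_N\wedge t$, where $t\in\pi^0(\RP^\infty)$ is the transfer of $1$ along $S^\infty\to\RP^\infty$. We write
\[
\tilde t=t-2:\Sigma^\infty\RP^\infty\to\Sph
\]
for the reduced transfer.

The functor $T$ is exact and lax symmetric monoidal, and the natural map $N\to N^{hC_2}\to TN$ is a symmetric monoidal transformation \cite[Theorem I.3.1]{NS18}. Hence if $R$ is an $E_\infty$-ring and $N$ is an $R$-module, then $TR$ is an $E_\infty$-ring, $TN$ is a $TR$-module, and $N\to TN$ is $R$-linear.

\section{Nilpotent transfer implies bounded exponent}

Here we prove Theorem \ref{nilp}. We first show that $k$ applications of $T$ turn $R$ into an Eilenberg-MacLane spectrum. We then use the nilpotence of the transfer to recover a module from its Tate constructions.

\begin{lem}\label{chartwo}
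Let $R$ be an $E_\infty$-ring with a unital map $MOr_k\to R$. Then $2=0$ in $\pi_0T^kR$, and every $T^kR$-module is an $H$-module.
\end{lem}

\begin{proof}
Let $V=(C_2)^k$, let $W$ be its real regular representation, and let $\Lambda$ be the M\"obius bundle on $S^1$, with $a=w_1(\Lambda)$. The virtual bundle $(\Lambda-1)\otimes W$ on $S^1\times BV$ descends to the quotient $\Sigma(BV_+)$, whose cohomology injects into that of $S^1\times BV$. As $a^2=0$, its total Stiefel-Whitney class is
\[
\prod_{\alpha\in H^1(BV)}\frac{1+\alpha+a}{1+\alpha}=1+a\,\frac{p'(1)}{p(1)},
\qquad\text{where } p(X)=\prod_{\alpha\in H^1(BV)}(X+\alpha).
\]
The roots of $p$ form a group, so $p$ is an additive polynomial and $p'$ is the constant $\prod_{\alpha\neq0}\alpha$. This has degree $2^k-1$, so the bundle is $k$-orientable.

The clutching function of the associated spherical fibration is the class $u\in\pi^0(BV)$ of the equivariant map $-1:S^W\to S^W$. The Thom spectrum is the cofibre of $u-1$, and it maps unitally to $R$. Hence
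\begin{equation}\label{uone}
u=1\quad\text{in }R^0(BV).
\end{equation}

A finite $V$-set $S$ defines a class $[S]\in R^0(BV)$, namely the composite of the equivariant transfer and projection $R\to R\wedge S_+\to R$. Segal's identification of the equivariant zero stem with the Burnside ring \cite[Section 8.5]{tD79} gives $u=[S_1]-[S_2]$. Here $|S_1^V|-|S_2^V|$ is the degree of $-1$ on the fixed sphere $(S^W)^V=S^1$, which is $-1$.

Write $V=V'\times C_2$ and consider the ring homomorphism
\[
R^0(BV)=(R^{hC_2})^0(BV')\longrightarrow (TR)^0(BV').
\]
If $C_2$ acts freely on $S$, then $(R\wedge S_+)^{tC_2}=0$, so $[S]$ maps to zero. For general $S$ it follows that $[S]$ maps to $[S^{C_2}]$. Repeating this $k$ times gives a ring homomorphism $R^0(BV)\to\pi_0T^kR$ that sends $[S]$ to $|S^V|$. It sends $u$ to $-1$, so (\ref{uone}) shows that $-1=1$ in $\pi_0T^kR$.

By the Hopkins-Mahowald theorem, an $E_2$-ring in which $2=0$ receives an $E_2$-map from $H$ \cite[Section 4]{MNN15}. This gives the last assertion.
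\end{proof}

\begin{thm}\label{nilp2}
Let $R$ be an $E_\infty$-ring with a unital map $MOr_k\to R$, and let $N$ be an $R$-module such that
\[
1_N\wedge t^{\wedge s}:N\wedge(\RP^\infty_+)^{\wedge s}\to N
\]
is null. Then $N$ has exponent at most $k(s-1)+1$.
\end{thm}

\begin{proof}
Let $J$ be the fibre of the transformation $\mathrm{id}\to T$. It is an exact functor on spectra. The composite $JN\to N\to N^{hC_2}$ lifts naturally through the norm. Restricting back along $N^{hC_2}\to N$, we see that $JN\to N$ factors naturally as
\[
JN\longrightarrow N\wedge\RP^\infty_+\xrightarrow{1\wedge t}N.
\]
By induction $J^sN\to N$ factors through $1_N\wedge t^{\wedge s}$, so it is null.

Let $\Phi$ be the cofibre of $J^s\to\mathrm{id}$. We have shown that $N$ is a retract of $\Phi N$. Applying the functor $\Phi$ repeatedly to this retraction shows that $N$ is a retract of $\Phi^kN$.

The tower $J^s\to\dots\to J\to\mathrm{id}$ gives $\Phi$ a filtration by exact functors with quotients $TJ^a$, for $0\leq a<s$. Thus $\Phi^kN$ has $k$ commuting filtrations. The total filtration has $k(s-1)+1$ quotients, namely
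\[
\bigvee_{a_1+\dots+a_k=j}TJ^{a_1}TJ^{a_2}\cdots TJ^{a_k}N,\qquad 0\leq j\leq k(s-1),
\]
where $0\leq a_i<s$. For any $E_\infty$-ring $R'$, the functor $J$ takes $R'$-modules to $R'$-modules, and $T$ takes $R'$-modules to $TR'$-modules. So each quotient is a $T^kR$-module, and has exponent at most $1$ by Lemma \ref{chartwo}. The theorem follows from the subadditivity of the exponent.
\end{proof}

\section{Lifting powers of primitive classes}\label{powersection}

With finite coefficients, a bound on the exponent lets us lift a power of any primitive class to homotopy. It is important that the power depends polynomially on the exponent and does not depend on the degree of the class. We use the Moore spectrum $\Sph/32$, which is an $E_2$-ring by a theorem of Burklund \cite[Theorem 1.2]{Bur22}.

We begin with a standard form of the Leibniz rule. Filtrations are decreasing, and filtered spectra carry the Day convolution product.

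\begin{lem}\label{leibniz}
Let $F$ be a filtered $E_2$-ring and $f\geq1$. Then
\[
B_f=\bigoplus_{d,s}\pi_d(F^s/F^{s+f})
\]
is a ring that is graded commutative with respect to $d$. The boundary maps $\partial:\pi_d(F^s/F^{s+f})\to\pi_{d-1}(F^{s+f}/F^{s+2f})$ form a derivation of $B_f$.
\end{lem}

\begin{proof}
Write $F(w)^s=F^{s-w}$ and let $\mathbf 1$ be the unit, so that the spectrum of maps $\mathbf 1(w)\to F$ is $F^w$. Let $K$ be the cofibre of $\mathbf 1(-f)\to\mathbf 1$. Then $(F\otimes K)^s=F^s/F^{s+f}$, and $K^s=0$ unless $-f<s\leq0$.

All cells of $K^{\otimes j}$ other than $\mathbf 1$ are suspensions of $\mathbf 1(w)$ with $w\leq -f$. Hence the unit $\mathbf 1\to K$ extends uniquely over $K^{\otimes j}$, and $K$ is a homotopy commutative and associative ring. This proves the first claim.

The map $\partial$ is induced by $K\to\Sigma\mathbf 1(-f)\to\Sigma K(-f)$. The spectra of maps from the bottom cell $\mathbf 1$ and the top cell $\Sigma^2\mathbf 1(-2f)$ of $K\otimes K$ to $\Sigma K(-f)$ are zero. So a map $K\otimes K\to\Sigma K(-f)$ is determined by its restrictions to $K\otimes\mathbf 1$ and $\mathbf 1\otimes K$. Both sides of the Leibniz rule restrict to $\partial$ on each.
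\end{proof}

\begin{prop}\label{powers}
Let $A_0$ be an $E_\infty$-ring, and suppose that $A=A_0\wedge\Sph/32$ has exponent at most $e$, where $e$ is a power of two.
\begin{enumerate}[(i)]
\item If $h\in H_*(A)$ is primitive and of even degree, then $h^{e^5}$ lies in the image of the Hurewicz map $\pi_*A\to H_*(A)$.
\item If $a,b\in\pi_*A$ have the same even degree and the same Hurewicz image, then $a^{16e}=b^{16e}$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Put $C^\bullet=H^{\wedge(\bullet+1)}\wedge A$ and $F^s=\Tot\tau_{\geq s}C^\bullet$. The Whitehead filtration is lax symmetric monoidal, so $F$ is a filtered $E_2$-ring. The connective ring $\Sph/32$ maps to $F^0$, so $32=0$ in all the rings $B_f$ of Lemma \ref{leibniz}. We have
\[
F^s/F^{s+f}=\Tot\tau_{[s,s+f)}C^\bullet .
\]
Projection to $C^0$ gives maps $\pi_d(F^d/F^{d+f})\to H_d(A)$, which are compatible with products. Say that a class \emph{has depth $f$} if it lies in the image. The classes of depth $1$ are exactly the primitive ones.

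If $x\in\pi_d(F^d/F^{d+f})$ and $d$ is even, then $\partial(x^{32})=32x^{31}\partial x=0$. So if a class of even degree has depth $f$, its $32$nd power has depth $2f$. After $\log_2e$ steps we find that $h^{e^5}$ has depth $e$.

Let $d$ be the degree of $h^{e^5}$, and choose a lift in $\pi_d\Tot\tau_{[d,d+e)}C^\bullet$. The spectrum $\Tot_e\tau_{\geq d+e}C^\bullet$ has no homotopy below degree $d$. Hence the restriction of the lift to $\Tot_e$ comes from $\pi_d\Tot_e\tau_{\geq d}C^\bullet$, and so $h^{e^5}$ comes from $\pi_d\Tot_eC^\bullet$. Its boundary in $\pi_{d-1}(I\wedge A)$ is therefore in the image of $I^{\wedge(e+1)}\wedge A\to I\wedge A$. That map is null, so $h^{e^5}$ comes from $\pi_dA$.

(ii) The difference $\delta=a-b$ lifts to $I\wedge A$. So $\delta^e$ factors through $I^{\wedge e}\wedge A\to A$ and is zero. For $0<i<e$ the binomial coefficient $\binom{16e}{i}=\frac{16e}{i}\binom{16e-1}{i-1}$ is divisible by $32$. Hence $(b+\delta)^{16e}=b^{16e}$.
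\end{proof}

\section{$k$-orientable bordism}

We now construct the ring to which the previous two sections will be applied, together with an Euler class and some manifolds that are oriented for it.

\subsection{Killing a power of the transfer}\label{Rsection}

Let $Y_l=(\RP^\infty)^{\wedge l}$, and let $\tau_l:Y_l\to Q_0S^0$ be adjoint to $\tilde t^{\wedge l}$.

\begin{lem}\label{doubling}
The map $\tau_l$ is trivial below $2^{l-1}$.
\end{lem}

\begin{proof}
There is nothing to prove for $l=1$. It suffices to show that if a pointed map $g:Y\to Q_0S^0$ is trivial below $c$, then the product $\tilde t\cdot g$ on $\RP^\infty\wedge Y$ is trivial below $2c$.

The class $t\cdot g\in\pi^0(\RP^\infty\times Y)$ is the transfer of $g$. By \cite{KP72} it is represented by
\[
\RP^\infty\times Y\longrightarrow S^\infty\times_{C_2}Y^2\xrightarrow{1\times g^2}S^\infty\times_{C_2}(Q_0S^0)^2\longrightarrow Q_0S^0,
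\]
where the first map is the diagonal and the last is given by the additive infinite loop structure. The homology of $S^\infty\times_{C_2}Y^2$ is spanned by the usual classes $e_i\otimes a\otimes a$ and $e_0\otimes a\otimes b$, for $a,b\in H_*(Y)$. In positive degrees below $2c$ all of these map to zero in $H_*(Q_0S^0)$, apart from the classes $e_0\otimes 1\otimes b=e_0\otimes b\otimes 1$, which map to $g_*b$.

So a class $y\in H^j(Q_0S^0)$ with $0<j<2c$ pulls back to the transfer of $g^*y\times1\in H^j(Y^2)$. On the diagonal this becomes the transfer of $1$ times $g^*y$, which is zero mod $2$. Hence $t\cdot g$ is trivial below $2c$. The same holds for its restriction $2g$ to $Y$, and therefore for the difference $\tilde t\cdot g=t\cdot g-2g$. The cohomology of the smash product injects into that of the product, which completes the proof.
\end{proof}

Fix $l\geq k+4$. The map $1+\tau_l:Y_l\to SG$ is the clutching function of a spherical fibration over $\Sigma Y_l$. Let $R_1$ and $R_2$ be the Thom spectra of the infinite loop maps
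\[
Q(BOr_k)\to BSO\qquad\text{and}\qquad Q(\Sigma Y_l)\to BSG,
\]
and put $R=R_1\wedge R_2$. By Section \ref{thomsection}, this is a connective $E_\infty$-ring with $\pi_0R=\Z$ and with a unital map from $MOr_k$. The composite of $\tilde t^{\wedge l}$ with its unit is null. There is also a ring map $R_1\to MSO$.

\begin{cor}\label{exponent}
For every finite complex $X$, the spectrum $A=R^{X_+}\wedge\Sph/32$ has exponent at most $k(l+3)+1$.
\end{cor}

\begin{proof}
Under the splitting $\Sigma^\infty\RP^\infty_+\simeq\Sph\vee\Sigma^\infty\RP^\infty$, the components of $t^{\wedge(l+4)}$ have the form $2^{l+4-i}\,\tilde t^{\wedge i}$. If $i\geq l$, such a component is null after smashing with any $R$-module. If $i<l$, it is divisible by $32$, and $32=0$ on $A$. Now apply Theorem \ref{nilp2} with $s=l+4$.
\end{proof}

\begin{prop}\label{PL}
For $D<2^{l-1}$ there is a homomorphism from $\pi_DR$ to the oriented PL bordism group $\Omega_D^{PL}$, and every class in its image contains a $k$-orientable manifold. On $\pi_DR_1$ it agrees with the composite $\pi_DR_1\to\pi_DMSO\to\Omega^{PL}_D$.
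\end{prop}

\begin{proof}
Localised at $2$, the space $G/Top$ is the product of the spaces $K(\Z_{(2)},4i)$ and $K(\Z/2,4i-2)$ for $i\geq 1$ \cite{MM79}. The reduced integral homology of $Y_l$ is killed by $2$. Hence a map from $Y_l$ to a Postnikov section of $G/Top$ is null if it is null after localisation at $2$, and the reduced $\Z_{(2)}$-cohomology of $Y_l$ injects into its mod $2$ cohomology. By Lemma \ref{doubling}, the composite
\[
Y_l\xrightarrow{1+\tau_l}SG\longrightarrow G/Top\longrightarrow\tau_{\leq D}(G/Top)
\]
is therefore null. So the restriction of $1+\tau_l$ to the $D$-skeleton $Y'$ of $Y_l$ lifts to $STop$.

The map $BSTop\to BSG$ is an infinite loop map \cite{BV68}, so $Q(\Sigma Y')\to BSG$ lifts to $BSTop$. It lifts further to $BSPL$, because its source is $4$-connected and $Top/PL\simeq K(\Z/2,3)$ \cite{KS77}. Thus our spherical fibration comes from an oriented PL bundle over
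\[
B=Q(BOr_k)\times Q(\Sigma Y'),
\]
namely the sum of the given vector bundle on the first factor and this lift on the second. It is $k$-orientable by Lemmas \ref{Qlemma} and \ref{doubling}.

The map $Q(\Sigma Y')\to Q(\Sigma Y_l)$ is $(D+1)$-connected, so the Thom spectrum over $B$ has the same $\pi_D$ as $R$. By PL transversality \cite{Wil66}, this group is the bordism group of PL $D$-manifolds whose stable normal bundle is pulled back from $B$. The total Stiefel-Whitney class of a manifold is inverse to that of its normal bundle, so these manifolds are $k$-orientable. Forgetting the map to $B$ gives the homomorphism.
\end{proof}

\subsection{An Euler class}

Let $\lambda$ be the Hopf line bundle over $\CP^\infty$, with $z=c_1(\lambda)$. From now on
\[
n=2^{k+1}.
\]
The bundle $n\lambda$ is $k$-orientable. We need a lift to $BOr_k$ that is zero on as much homology as possible.

Let $\phi(m)$ count the integers in $[1,m]$ that are congruent to $0$, $1$, $2$ or $4$ modulo $8$, and let $BO[m]$ be the $m$-connected cover of $BO$. We use two parts of Stong's computation \cite{Sto63}. First, the universal bundle over $BO[m]$ is $\phi(m)$-orientable. Second, the ring $H^*(BO[m])$ is generated by the Stiefel-Whitney classes together with the Steenrod operations on the class $\iota$ of lowest positive degree.

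\begin{lem}\label{sparse}
The classifying map of $n\lambda$ has a lift $\CP^\infty\to BOr_k$ that induces zero on $H_{2j}$ whenever $n\nmid j$.
\end{lem}

\begin{proof}
Choose $m$ with $\phi(m)=k$, and let $L$ be the real Hopf bundle on $\RP^\infty$. The bundle $2^kL$ is stably trivial on $\RP^m$ \cite{Ada62}, so it lifts to a map $g:\RP^\infty\to BO[m]$. Put $g_1=2g$ and $g_2=2g_1$, using the Whitney sum. The class $\iota$ is primitive for this sum, so $g_1^*\iota=g_2^*\iota=0$. Hence the image of $g_j^*$ is generated by the Stiefel-Whitney classes of $2^{k+j}L$. It is concentrated in degrees divisible by $2^{k+j}$.

For $j=1,2$ let $U_j$ be the double mapping cylinder of
\[
\CP^\infty\longleftarrow\RP^\infty\xrightarrow{\ g_j\ }BO[m].
\]
The bundle $2^k\lambda$ and the universal bundle glue to a stable bundle $\xi_1$ over $U_1$. We can regard $U_2$ as the homotopy pushout of $U_1\leftarrow BO[m]\xrightarrow{2}BO[m]$. Then $2\xi_1$ and the universal bundle glue to a stable bundle $\xi_2$ over $U_2$, which restricts to $n\lambda$ on $\CP^\infty$.

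We claim that $\xi_2$ is $k$-orientable. For $0<i<2^k$, the class $w_i(\xi_j)$ vanishes on both ends of $U_j$, so it lies in the image of the Mayer-Vietoris coboundary. Classes in this image have square zero. Since $w(2\xi_1)=w(\xi_1)^2$, it follows that $w_i(\xi_2)$ restricts to zero on $U_1$. For both values of $j$, the coboundary maps $H^{\mathrm{odd}}(\RP^\infty)$ isomorphically onto its image. So restriction from $U_2$ to $U_1$ is injective on this image, and $w_i(\xi_2)=0$.

Hence $\xi_2$ lifts to $BOr_k$, and we take the composite $\CP^\infty\to U_2\to BOr_k$. A class on $\CP^\infty$ that extends over $U_2$ restricts on $\RP^\infty$ to a class in the image of $g_2^*$. The restriction $H^*(\CP^\infty)\to H^*(\RP^\infty)$ is injective, so such a class is zero unless its degree is divisible by $2^{k+2}=2n$. The lemma follows by duality.
\end{proof}

This lift gives a Thom class for $n\lambda$ in $R_1$-cohomology. Its restriction to the zero section is an Euler class
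\[
\varepsilon\in R_1^{2n}(\CP^\infty).
\]
Consider the image of $\varepsilon$ in $(H\wedge R)^*(\CP^\infty)=H_*(R)[[z]]$. The coefficient of $z^{n+j}$ is the image of the generator of $H_{2j}(\CP^\infty)$ under the lift and the Thom isomorphism. By Lemma \ref{sparse} the image of $\varepsilon$ therefore has the form
\begin{equation}\label{series}
z^n+b_1z^{2n}+b_2z^{3n}+\cdots,\qquad b_i\in H_{2ni}(R).
\end{equation}

\subsection{Projective bundles}

For $r\geq1$ let $P_r$ be the bundle of lines in $\mathcal O(-2)\oplus\mathcal O^{r-1}$ over $\CP^1$. It is a complex manifold of complex dimension $r$. The dual of its tautological line bundle defines a map $P_r\to\CP^\infty$, along which we pull back $\lambda$ and $z$.

\begin{lem}\label{Pr}
The manifold $P_r$ has the following properties.
\begin{enumerate}[(i)]
\item In integral cohomology, $\langle z^r,[P_r]\rangle=2$.
\item If $r$ is a power of two, then $w(P_r)=1$.
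\item For $i\geq 0$, the zero locus of a transverse section of $i\lambda$ has signature $2$ if $i=r$, and signature $0$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
The integral cohomology ring is $\Z[a,z]/(a^2,\,z^r-2az^{r-1})$, and $az^{r-1}$ is the orientation class. This gives (i). The total Chern class is
\[
(1+z-2a)(1+z)^{r-1}(1+2a).
\]
If $r$ is a power of two, it reduces mod $2$ to $1+z^r=1$, which gives (ii).

For $i<r$ we can take the zero locus to be $P_{r-i}$. The middle cohomology of this manifold is either zero, or of rank two with a non-zero class of square zero. So its signature vanishes. For $i=r$ use (i), and for $i>r$ the zero locus is empty.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

We will construct an explicit bordism class whose signature is four times an odd number, and then show that it is divisible by four in $\pi_*R$.

On $\CP^\infty\times\CP^\infty$ let $\lambda_1,\lambda_2$ be the two Hopf bundles, with first Chern classes $x,y$. Let $\varepsilon_1,\varepsilon_2,\varepsilon_3$ be the pull-backs of $\varepsilon$ along the classifying maps of $\lambda_1$, $\lambda_2$ and $\lambda_1\otimes\lambda_2$. Put
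\[
\Delta=\varepsilon_3-\varepsilon_1-\varepsilon_2,\qquad E=\varepsilon_1\varepsilon_2\varepsilon_3 .
\]
These classes have degrees $2n$ and $6n$. We use the same letters for their images in other cohomology theories and for their pull-backs to other spaces.

\begin{lem}\label{quotient}
There is a class $h\in(H\wedge R)^{-4n}(\CP^\infty\times\CP^\infty)$ with $\Delta=Eh$. Its two images in $(H\wedge H\wedge R)^*(\CP^\infty\times\CP^\infty)$ agree.
\end{lem}

\begin{proof}
Write $\bar x=x^n$ and $\bar y=y^n$, so that $(x+y)^n=\bar x+\bar y$ mod $2$. By (\ref{series}), the class $E$ is $\bar x\bar y(\bar x+\bar y)$ times a unit of $H_*(R)[[x,y]]$, and
\[
\Delta=\sum_{i\geq 1}b_i\big((\bar x+\bar y)^{i+1}-\bar x^{i+1}-\bar y^{i+1}\big).
\]
Each bracket is a polynomial in $\F_2[\bar x,\bar y]$ that vanishes for $\bar x=0$, for $\bar y=0$ and for $\bar x=\bar y$. So it is divisible by $\bar x\bar y(\bar x+\bar y)$, and $h$ exists.

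Let $d_0,d_1$ be the two ring maps to $(H\wedge H\wedge R)$-cohomology. They agree on $\Delta$ and on $E$, because these come from $R$-cohomology. Hence $d_0(E)\,(d_0h-d_1h)=0$. The target is a power series ring on $d_0x$ and $d_0y$, in which $d_0x$, $d_0y$ and their sum are not zero divisors. So $d_0(E)$ is not a zero divisor either, and $d_0h=d_1h$.
\end{proof}

\begin{thm}\label{signature}
For every $k\geq1$ there is a power of two $D<2^{k+49}k^{12}$ and a connected $k$-orientable PL manifold of dimension $D$ with odd signature.
\end{thm}

\begin{proof}
Take $l=60k$ in Section \ref{Rsection}. Let $e$ be the least power of two greater than $k(l+3)$, and put
\[
q=16e^6,\qquad r=nq,\qquad D=4r=2^{k+7}e^6.
\]
Since $e\leq 2k(60k+3)<2^7k^2$, we have $D<2^{k+49}k^{12}<2^{l-1}$. So Proposition \ref{PL} applies in dimension $D$, and the signature defines a homomorphism $\sigma:\pi_DR\to\Z$.

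Let $X=P_r\times P_{2r}$, with its map to $\CP^\infty\times\CP^\infty$. This is a smooth manifold of dimension $6r$. By Lemma \ref{Pr}(ii) its normal bundle lifts to $BOr_k$, so it has a fundamental class $[X]$ in $R_1$-homology, which we take compatible with the complex orientation. Define
\[
\beta=\langle\Delta^q,[X]\rangle\in\pi_{6r-2r}R_1=\pi_DR_1 .
\]

\emph{Step 1: $\sigma(\beta)$ is four times an odd number.}
Let $u,v$ be the Euler classes of $\lambda_1,\lambda_2$ in $MSO$-cohomology, and let $\Gamma(u,v)$ be that of $\lambda_1\otimes\lambda_2$. The image of $\beta$ in $\pi_DMSO$ is
\[
\big\langle(\Gamma(u,v)^n-u^n-v^n)^q,[X]\big\rangle .
\]
The class $\langle u^iv^j,[X]\rangle$ is a product of two zero loci. By Lemma \ref{Pr}(iii) its signature is $4$ if $(i,j)=(r,2r)$, and $0$ otherwise. By Hirzebruch's signature theorem, taking signatures of the coefficients of $\Gamma$ gives the addition law $(u+v)/(1+uv)$ of the hyperbolic tangent. So $\sigma(\beta)$ is four times the coefficient of $u^rv^{2r}$ in
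\[
\left(\Big(\frac{u+v}{1+uv}\Big)^n-u^n-v^n\right)^q\in\Z[[u,v]].
\]
Since $n$ and $q$ are powers of two, this series is congruent mod $2$ to
\[
\Big(\frac{u+v}{1+uv}-u-v\Big)^{r}\equiv\frac{u^rv^r(u^r+v^r)}{1+u^rv^r}.
\]
The coefficient of $u^rv^{2r}$ is therefore odd.

\emph{Step 2: $\beta$ is divisible by four in $\pi_DR$.}
By Corollary \ref{exponent}, the ring $A=R^{X_+}\wedge\Sph/32$ has exponent at most $e$. As $X$ is a finite complex, the class $h$ of Lemma \ref{quotient} gives a primitive class in $H_{4n}(A)$. By Proposition \ref{powers}(i), $h^{e^5}$ is the Hurewicz image of some $\tilde h\in\pi_*A$. Then $\Delta^{e^5}$ and $E^{e^5}\tilde h$ have the same Hurewicz image, so Proposition \ref{powers}(ii) gives
\begin{equation}\label{divides}
\Delta^q=E^q\,\tilde h^{16e}\quad\text{in }\pi_*A.
\end{equation}

The degree of $E^q$ is $6r=\dim X$. Because $R$ is connective with $\pi_0R=\Z$, the map $R^{6r}(X)\to H^{6r}(X;\Z)$ is an isomorphism. It sends $E^q$ to the ordinary Euler class
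\[
x^ry^r(x+y)^r=x^ry^{2r},
\]
where we used $x^{r+1}=0$. By Lemma \ref{Pr}(i) this is four times a generator. So $E^q$ is divisible by four, and by (\ref{divides}) so is the image of $\Delta^q$ in $\pi_*A$.

Now reduce along $\Sph/32\to\Sph/4$. Multiplication by four is null on $\Sph/4$, so $\Delta^q$ maps to zero in $\pi_*(R^{X_+}\wedge\Sph/4)$. This means that $\Delta^q=4\theta$ for some $\theta\in R^{2r}(X)$. Hence $\beta=4\gamma$ in $\pi_DR$, where $\gamma=\langle\theta,[X]\rangle$.

By the two steps together, $\sigma(\gamma)$ is odd. Proposition \ref{PL} represents the image of $\gamma$ by a $k$-orientable PL manifold, and one of its components has odd signature.
\end{proof}

\begin{cor}\label{mainthm2}
For every $k\geq1$ there is a power of two $D<2^{k+49}k^{12}$ such that $k$-orientable PL manifolds with odd Euler characteristic exist in every dimension divisible by $D$. The least positive dimension of a $k$-orientable PL manifold, topological manifold or Poincar\'e complex with odd Euler characteristic lies between $2^{k+1}$ and $2^{k+49}k^{12}$.
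\end{cor}

\begin{proof}
By Poincar\'e duality the signature and the Euler characteristic have the same parity, so the manifold of Theorem \ref{signature} has odd $\chi$. Its Cartesian powers are again $k$-orientable with odd $\chi$. A PL manifold is also a topological manifold and a Poincar\'e complex, which gives the upper bound in all three cases. The lower bound is \cite[Theorem 1.2]{Hoe17}.
\end{proof}

\end{document}
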